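\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\G}{\boldsymbol{G}}
\newcommand{\HH}{\boldsymbol{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{Distribution of the independence number\\ of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

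\begin{abstract}
For every fixed $c>0$, we show that the independence number of $G(n,c/n)$ is asymptotically normal, with variance asymptotic to a positive multiple of $n$. The proof uses a general criterion for graph parameters whose local perturbations superpose on average, and needs no description of the maximum independent sets. We also treat $G(n,m)$, obtain local limit theorems in both models, and show that the limiting independence ratio is continuously differentiable in $c$.
\end{abstract}

\section{Introduction}

The independence number $\alpha(G)$ of a random graph with bounded average degree $c$ is a basic example of a random optimisation problem. Karp and Sipser \cite{KS} found its first order asymptotics for $c\le e$, and Frieze \cite{Frieze} estimated it for large $c$. Bayati, Gamarnik and Tetali \cite{BGT} proved that $\alpha(G(n,c/n))/n$ converges for every $c$.

Less is known about the fluctuations. They have order $\sqrt n$, and for $c<1$ they are governed by the numbers of tree components, which are asymptotically normal by a theorem of Pittel \cite{Pittel}. For $c<e$, repeated leaf removal ties $\alpha$ to the matching number, for which Glasgow, Kwan, Sah and Sawhney \cite{GKSS} proved a Central Limit Theorem (CLT). For $c>e$, leaf removal stops at a core of linear size, and we know of no limit law for any such $c$. Neighbouring models behave differently: the fluctuations are bounded in random regular graphs of large degree \cite{DSS} and in $G(n,p)$ with $p>n^{-2/3+\eps}$ \cite{BH}.

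CLTs are available for several other global parameters of sparse random structures. Examples are optimal weighted matchings \cite{Cao,JLS}, the logarithm of the number of solutions of random 2-SAT \cite{2SAT}, and the free energy of the Ising ferromagnet \cite{Ising}. Such results rest on a local description of the solutions, which is not available for independent sets with large $c$. The CLT of Chen, Dey and Panchenko \cite{CDP} for dense spin glasses rests instead on the Parisi formula.

We obtain the limit law at all densities. All asymptotics refer to $n\to\infty$.

\begin{thm}\label{T:alpha}
For every $c>0$ there is $\sigma=\sigma(c)>0$ such that, if $np\to c$ and $\G\sim G(n,p)$, then
\[
\frac{\Var \alpha(\G)}{n}\to\sigma^2
\qquad\text{and}\qquad
\frac{\alpha(\G)-\E\alpha(\G)}{\sigma\sqrt n}\xrightarrow{d}\mathcal N(0,1).
\]
\end{thm}

Our criterion resembles one of Isaev, Southwell and Zhukovskii \cite{ISZ}, whose terminology we adopt. They showed that a parameter of a uniform random tree, with large enough variance, is asymptotically normal if each local perturbation has a bounded effect and the effects of distant perturbations superpose. No formula or recurrence for the parameter is required. For the independence number we cannot expect exact superposition, since one new edge may change the maximum independent sets everywhere. We therefore require superposition only after averaging over most of the edges.

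Fix $c>0$ and $p=p(n)$ with $np\to c$. Let $\delta=\delta(c)>0$ be the small constant from Lemma~\ref{L:sub}. Call the first $\lfloor\delta n\rfloor$ vertices of $\G$ \emph{inner} and the other $n':=n-\lfloor\delta n\rfloor$ vertices \emph{outer}. Then $\G=\HH\cup\Gamma$, where $\HH$ is the spanning subgraph formed by the edges that meet an inner vertex, and $\Gamma\sim G(n',p)$ is an independent graph on the outer vertices.

A \emph{marked graph} is a finite graph whose vertices are declared inner or outer, with no two outer vertices adjacent. Let $\calT$ be the set of isomorphism classes of marked trees. For $\tau\in\calT$, let $|\tau|$ be the number of vertices and $\out(\tau)$ the number of outer vertices. We identify a marked forest with the vector $(H_\tau)_{\tau\in\calT}$ of its component counts, so that addition is disjoint union. For $X\in\mathbb R^{\calT}$, put
\[
\|X\|:=\sum_\tau|\tau|\,|X_\tau|,\qquad \out(X):=\sum_\tau\out(\tau)X_\tau .
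\]
If $\tau$ has $i$ inner and $j$ outer vertices, the expected number of components of $\HH$ isomorphic to $\tau$ is $(\nu_\tau+o(1))n$, where
\[
\nu_\tau:=\frac{\delta^i(1-\delta)^j c^{\,i+j-1}e^{-ci-c\delta j}}{\aut(\tau)}>0 .
\]
A sequence of marked forests $H=H_n$ is \emph{typical} if $\out(H)=n'$ and $\|H/n-\nu\|\to0$.

A \emph{graph parameter} is a real function $F$ on finite graphs that is invariant under isomorphism. It is \emph{Lipschitz} if adding an edge changes it by at most $1$. For a marked graph $H$ with $n'$ outer vertices, place $\Gamma$ on these vertices and define
\[
\Phi_n(H):=\E F(H\cup\Gamma).
\]
Thus $\Phi_n(\HH)$ is the value of the edge exposure martingale of $F(\G)$ once $\HH$ has been revealed. Let $\tau^\circ$ be $\tau$ with its edges deleted, and let $e_\tau:=\tau-\tau^\circ$. Adding $e_\tau$ to a forest is the local perturbation that assembles a copy of $\tau$ from isolated vertices. We say that $F$ is \emph{superposable} if there are numbers $w_\tau$, $\tau\in\calT$, such that
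\begin{equation}\label{eq:super}
\Phi_n(H+me_\tau)-\Phi_n(H)=mw_\tau+o(m)
\end{equation}
for every typical $H$ and all integers $m=m(n)\to\infty$ with $m=o(n)$. Since $w_\tau$ does not depend on $H$, the effect of one batch of perturbations is asymptotically unaffected by other batches.

For a graph $S$ without isolated vertices, write $v(S)$ and $e(S)$ for its numbers of vertices and edges, and let
\[
Y_S:=\sum_{S'}\ \prod_{e\in S'}\bigl(\mathbf 1_{e\in\G}-p\bigr),
\]
where $S'$ runs over the copies of $S$ in the complete graph on $[n]$.

\begin{thm}\label{T:main}
Let $F$ be Lipschitz and superposable. Then there are numbers $a_S$, indexed by the unmarked trees $S$ with at least one edge, such that for every $r\ge1$,
\begin{equation}\label{eq:expansion}
\limsup_{n\to\infty}\frac1n\,\E\Bigl(F(\G)-\E F(\G)-\sum_{e(S)\le r}a_SY_S\Bigr)^2\le\frac cr .
\end{equation}
Moreover, $\Var F(\G)/n\to\sigma^2:=\sum_S a_S^2\,c^{e(S)}/\aut(S)<\infty$, and
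\[
n^{-1/2}\bigl(F(\G)-\E F(\G),\ e(\G)-\E e(\G)\bigr)
\]
converges in distribution to a centred normal vector with variances $\sigma^2$ and $c/2$.
\end{thm}

As an illustration, let $F$ be half the number of isolated vertices. Then $\Phi_n$ is a linear function of the numbers of isolated inner and outer vertices of $H$, with convergent coefficients, so \eqref{eq:super} holds. On the other hand, $|F(\G)-\E F(\G)|$ is Lipschitz and has a non-normal limit. Some assumption beyond the Lipschitz property is therefore needed.

For the independence number we cannot compute $w_\tau$, and we prove \eqref{eq:super} by a uniqueness argument. One ingredient is the following lower tail bound, in which a small reduction of the density takes the place of the usual self-bounding assumption.

\begin{thm}\label{T:tail}
Let $W$ be a finite set, and let $f:2^W\to\mathbb R$ satisfy $f(I\cup\{i\})-f(I)\in\{0,1\}$ for all $I\subseteq W$ and $i\in W$. Let $I_t$ contain each element of $W$ independently with probability $1-e^{-t}$. Then, for all $t,y>0$,
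\[
\E e^{-yf(I_t)}\le e^{-y\,\E f(I_s)},\qquad\text{where } s=t\,\frac{1-e^{-y}}{y}.
\]
\end{thm}

\begin{remark}
Our argument gives neither a rate of convergence nor a closed formula for $\sigma(c)$. It also does not show that $\E\alpha(\G)$ can be replaced by a linear function of $n$ in Theorem~\ref{T:alpha}.
\end{remark}

In Section~\ref{S:alpha} we show that the independence number is superposable and deduce Theorem~\ref{T:alpha}. Section~\ref{S:more} treats $G(n,m)$, point probabilities, and the dependence on $c$. Section~\ref{S:tools} collects standard estimates, and Theorems~\ref{T:main} and~\ref{T:tail} are proved in Sections~\ref{S:main} and~\ref{S:tail}. The last three sections do not use Sections~\ref{S:alpha} and~\ref{S:more}.

\section{Independence number}\label{S:alpha}

Throughout this section $F=\alpha$. A vertex is \emph{frozen} if it belongs to every maximum independent set. Deleting a vertex lowers $\alpha$ by one if the vertex is frozen, and adding an edge lowers $\alpha$ by one if both its ends are frozen. In all other cases these operations leave $\alpha$ unchanged. In particular, $\alpha$ is Lipschitz.

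We first show that $\Phi_n/n$ has a concave limit, and we take a supporting linear functional at $\nu$. Concavity alone does not exclude a corner at $\nu$, and it says nothing about perturbations of size $o(n)$. Both difficulties are resolved by Lemmas~\ref{L:branches} and~\ref{L:unique}.

\subsection{The concave limit}

The next lemma uses the interpolation method as in \cite{BGT}. Salez \cite{Salez} proved the analogous concavity with respect to the degree distribution.

\begin{lemma}\label{L:concave}
There is a concave Lipschitz function $\varphi$ on the cone $\{\rho\in[0,\infty)^{\calT}:\|\rho\|<\infty\}$ such that $\Phi_n(H_n)/n\to\varphi(\rho)$ for all marked forests $H_n$ with $\out(H_n)=n'$ and $\|H_n/n-\rho\|\to0$.
\end{lemma}

\begin{proof}
Let $a=c(1-\delta)$. Given a marked forest $H$ with $M$ outer vertices, add a Poisson number of edges $uv$, with mean $a/(2M)$, independently for each ordered pair $(u,v)$ of outer vertices. We allow $u=v$, and a vertex with a loop belongs to no independent set. Let $\Psi(H)$ be the expected independence number of the resulting graph. We claim that
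\begin{equation}\label{eq:superadd}
\Psi(H_1)+\Psi(H_2)\le\Psi(H_1+H_2)\le\Psi(H_1)+(1+a)\|H_2\|.
\end{equation}

Let $M_i=\out(H_i)$ and $M=M_1+M_2$. If $M_1M_2=0$, the first inequality is an equality. Otherwise, for $\theta\in[0,1]$, give every ordered pair of outer vertices the mean $\theta a/(2M)$, increased by $(1-\theta)a/(2M_i)$ if both vertices lie in $H_i$. Let $b_i$ be the number of frozen outer vertices in $H_i$. The derivative of the expected independence number with respect to $\theta$ is
\[
\frac a2\,\E\left[\frac{b_1^2}{M_1}+\frac{b_2^2}{M_2}-\frac{(b_1+b_2)^2}{M}\right]\ge0 .
\]
This proves the first inequality. For the second, delete the vertices of $H_2$, and then raise the means inside $H_1$ from $a/(2M)$ to $a/(2M_1)$. The last step adds at most $aM_2/2$ edges on average.

Comparing two forests with their coordinatewise minimum, we get from \eqref{eq:superadd} that $|\Psi(H)-\Psi(H')|\le(1+a)\|H-H'\|$. By Fekete's lemma, $\varphi(H):=\lim_{k}\Psi(kH)/k$ exists. This function is homogeneous, superadditive and Lipschitz. It extends by homogeneity to finitely supported rational vectors, and by continuity to the whole cone, where it is concave.

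To see that $\Psi(H_n)/n\to\varphi(\rho)$, approximate $\rho$ by a vector $H/k$ and compare $H_n$ with $\lfloor n/k\rfloor H$. Finally, since $n'p\to a$, the random edges defining $\Psi(H_n)$ can be coupled with $\Gamma$ so that they differ in $o(n)$ edges on average. Hence $\Phi_n(H_n)=\Psi(H_n)+o(n)$.
\end{proof}

Consider the space of finitely supported real vectors $X$ with $\out(X)=0$. All coordinates of $\nu$ are positive, so $\varphi$ has a finite one-sided derivative at $\nu$ in every such direction. This derivative is superadditive and positively homogeneous. By the Hahn--Banach theorem, it is bounded above by a linear functional $\lambda$, which we now fix. Concavity gives
\begin{equation}\label{eq:support}
\varphi(\nu+X)\le\varphi(\nu)+\lambda(X)\qquad\text{whenever }\nu+X\ge0 .
\end{equation}

\subsection{Effects of local perturbations}

Let $\calX$ be the group of finitely supported integer vectors $X$ with $\out(X)=0$. If $H$ is typical and $X\in\calX$, then $H+X$ is a marked forest for large $n$, and it is typical as well. Define
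\[
g(X):=\sup_{(H_n)\text{ typical}}\ \limsup_{n\to\infty}\,\bigl(\Phi_n(H_n+X)-\Phi_n(H_n)\bigr).
\]
One can pass from $H$ to $H+X$ by deleting and inserting at most $\|X\|$ inner vertices. Therefore
\begin{equation}\label{eq:Lip}
|\Phi_n(H+X)-\Phi_n(H)|\le\|X\| ,
\end{equation}
and $g$ is finite. It is also subadditive.

By a \emph{rooted tree} we mean a marked tree with a distinguished inner vertex. For a rooted tree $A$, let $A'$ be the forest left after deleting the root, and put
\[
[A]:=A-A'\in\calX .
\]
These vectors generate $\calX$, because deleting the inner vertices of any $\tau$ one by one leaves $\out(\tau)$ isolated outer vertices. If $A$ is a component of $H$, then
\begin{equation}\label{eq:frozen}
\Phi_n(H)-\Phi_n(H-[A])=\Pr(\text{the root of $A$ is frozen in }H\cup\Gamma).
\end{equation}
For the one-vertex rooted tree, denoted by $\bullet$, this probability equals $1$, since $\Gamma$ has no edges at inner vertices.

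Write $x(A):=\lambda([A])$. By \eqref{eq:frozen} and Lemma~\ref{L:concave}, for small $t>0$ we have
\[
\varphi(\nu+t[A])\ge\varphi(\nu),\qquad \varphi(\nu-t[A])\ge\varphi(\nu)-t,\qquad \varphi(\nu+t[\bullet])=\varphi(\nu)+t .
\]
Together with \eqref{eq:support}, this yields
\begin{equation}\label{eq:x}
0\le x(A)\le1,\qquad x(\bullet)=1 .
\end{equation}

For rooted trees $A$ and $R$, let $A\circ R$ be obtained by joining their roots by an edge and keeping the root of $A$. Then $A\circ R$ and $R\circ A$ are the same unrooted tree $J$, while $(A\circ R)'=A'+R$ and $(R\circ A)'=R'+A$. It follows that
\begin{equation}\label{eq:reroot}
[A]-[A\circ R]=A+R-J=[R]-[R\circ A].
\end{equation}
We write $A\circ R^K$ for the result of attaching $K$ copies of $R$ to the root of $A$ in this way.

\subsection{Vertices with many branches}

A vertex with many branches is rarely frozen. It is essential that the constant in the next lemma does not depend on $R$, because we will have no lower bound on $x(R)$.

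\begin{lemma}\label{L:branches}
For all rooted trees $A,R$ with $x(R)>0$ and all $K\ge1$,
\[
g\bigl([A\circ R^K]\bigr)\le\frac{12}{Kx(R)} .
\]
\end{lemma}

\begin{proof}
Let $B=A\circ R^K$ and $\theta=12/(Kx(R))$. We may assume that $\theta<1$. Let $H$ be typical, and put $\eps=\nu_B/2$, $M=\lfloor\eps n\rfloor$ and $m=\lceil\theta M\rceil$. Choose $M$ components of $H$ isomorphic to $B$, and call their roots \emph{centres}. By symmetry and \eqref{eq:frozen}, it suffices to show that the event
\[
\mathcal E:=\{\text{at least $m$ centres are frozen in }H\cup\Gamma\}
\]
has probability $o(1)$.

Let $H^0=H-M[B]$ be the forest with the centres deleted. Let $W$ be the set of roots of the $MK$ copies of $R$ that were attached to them. The centres partition $W$ into $M$ groups of size $K$. Any other such partition gives a forest isomorphic to $H$, by an isomorphism that fixes the centres. Since the law of $\Gamma$ is invariant under permutations, we may fix $H^0$ and take the partition to be uniformly random and independent of $\Gamma$.

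For $I\subseteq W$, define
\[
f(I):=\alpha(H^0\cup\Gamma)-\alpha\bigl((H^0\cup\Gamma)-I\bigr).
\]
For each value of $\Gamma$, this function satisfies the assumption of Theorem~\ref{T:tail}. On the event $\mathcal E$, a maximum independent set of $H\cup\Gamma$ contains $m$ centres, and so it avoids the union $U$ of their groups. After removing all centres from this set, we still have at least $\alpha(H^0\cup\Gamma)-M$ vertices. Thus $f(U)\le M$.

There are at most $2^M$ choices of $m$ centres. For each fixed choice, $U$ is a uniform random subset of $W$ of size $mK$. By Markov's inequality, $|I_{\theta/2}|\le mK$ with probability at least $1/2$. Since $f$ is increasing,
\[
\Pr(f(U)\le M\mid\Gamma)\le2\,\Pr(f(I_{\theta/2})\le M\mid\Gamma).
\]
Applying Theorem~\ref{T:tail} with $y=1$, we obtain
\begin{equation}\label{eq:union}
\Pr(\mathcal E\mid\Gamma)\le2^{M+1}\exp\bigl(M-\E[f(I_s)\mid\Gamma]\bigr),\qquad s=\tfrac12\theta(1-e^{-1}).
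\end{equation}

Put $q=1-e^{-s}$ and note that $q\ge s-s^2/2\ge\theta/4$. Deleting $I_s$ from $H^0$ gives the forest $H^0-|I_s|\,[R]$. After division by $n$, it converges in probability to $\nu-\eps[B]-\eps qK[R]$. By Lemma~\ref{L:concave}, \eqref{eq:support} and $x(B)\ge0$,
\[
\E\Phi_n\bigl(H^0-|I_s|\,[R]\bigr)\le n\varphi(\nu)-MqKx(R)+o(n)\le n\varphi(\nu)-3M+o(n).
\]
On the other hand, $\Phi_n(H^0)\ge\Phi_n(H)-M=n\varphi(\nu)-M+o(n)$. Hence $\E f(I_s)\ge2M-o(n)$.

Changing one edge of $\Gamma$ changes $\E[f(I_s)\mid\Gamma]$ by at most $2$, so this random variable has variance $O(n)$ by Lemma~\ref{L:conc}. It therefore exceeds $1.9M$ with probability $1-o(1)$. In that case the right side of \eqref{eq:union} is at most $2(2e^{-0.9})^M=o(1)$.
\end{proof}

We now combine this bound with the identity \eqref{eq:reroot} in a minimum principle.

\begin{lemma}\label{L:unique}
If $\mu:\calX\to\mathbb R$ is additive and $\mu\le g$, then $\mu=\lambda$ on $\calX$.
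\end{lemma}

\begin{proof}
By \eqref{eq:frozen}, we have $g(-[A])\le0$ and $g(\pm[\bullet])=\pm1$. Hence $\mu([A])\ge0$ for every rooted tree $A$, and $\mu([\bullet])=1$. Define
\[
\kappa:=\inf_{R:\ x(R)>0}\frac{\mu([R])}{x(R)}\in[0,1],\qquad d(A):=\mu([A])-\kappa\,x(A).
\]
Then $d(A)\ge0$ for all $A$. Applying the additive map $\mu-\kappa\lambda$ to \eqref{eq:reroot}, we find that
\[
d(A)-d(A\circ R)=d(R)-d(R\circ A)\le d(R).
\]
Use this inequality for $A,A\circ R,\ldots,A\circ R^{K-1}$ and sum. If $x(R)>0$, then Lemma~\ref{L:branches} gives
\[
d(A)\le Kd(R)+d(A\circ R^K)\le Kd(R)+\mu\bigl([A\circ R^K]\bigr)\le Kd(R)+\frac{12}{Kx(R)} .
\]

Let $\eta\in(0,1)$. By the definition of $\kappa$, there is $R$ with $x(R)>0$ and $d(R)\le\eta^2x(R)$. Taking $K=\lceil1/(\eta x(R))\rceil$, we get $d(A)\le14\eta$. Thus $d$ vanishes identically. From $d(\bullet)=0$ and \eqref{eq:x} we get $\kappa=1$. So $\mu$ and $\lambda$ agree on the generators $[A]$ of $\calX$.
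\end{proof}

\subsection{Asymptotic normality of the independence number}

\begin{lemma}\label{L:super}
The independence number is superposable, with $w_\tau=\lambda(e_\tau)$.
\end{lemma}

\begin{proof}
For $X\in\calX$, let $\bar g(X):=\lim_kg(kX)/k\le g(X)$. This function is subadditive and homogeneous over the positive integers, so it extends to a sublinear functional on the rational span of $\calX$. By the Hahn--Banach theorem, for each $X$ there is an additive $\mu\le\bar g$ with $\mu(X)=\bar g(X)$. Lemma~\ref{L:unique} now shows that $\bar g=\lambda$ on $\calX$.

Let $H$ be typical, let $m\to\infty$ with $m=o(n)$, and fix $k$. For any choice of $j=j(n)\in\{0,\ldots,m\}$, the sequence $H+jX$ is typical. Hence
\[
\max_{0\le j\le m}\bigl(\Phi_n(H+jX+kX)-\Phi_n(H+jX)\bigr)\le g(kX)+o(1).
\]
We sum over $\lfloor m/k\rfloor$ consecutive steps and bound the remainder by \eqref{eq:Lip}. This gives
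\[
\limsup_{n\to\infty}\frac{\Phi_n(H+mX)-\Phi_n(H)}{m}\le\frac{g(kX)}{k}.
\]
The right side tends to $\lambda(X)$ as $k\to\infty$. The matching lower bound follows by applying the same estimate to $H+mX$ and $-X$. Taking $X=e_\tau$ proves \eqref{eq:super}.
\end{proof}

It remains to bound the variance from below.

\begin{lemma}\label{L:smooth}
Let $Z$ be the independence number of $G(n,p)$ with $np\to c$, or of $G(n,m)$ with $2m/n\to c$. Then $\Var Z=\Omega(n)$ and
\[
\max_j|\Pr(Z=j+1)-\Pr(Z=j)|=O(1/n).
\]
\end{lemma}

\begin{proof}
Let $J$ be the number of components that are trees on four vertices. In both models $\E J=\Theta(n)$. One edge changes $J$ by at most $2$, so $\Pr(J<\E J/2)=O(1/n)$ by Lemma~\ref{L:conc}.

Condition on the vertex sets of these components and on the rest of the graph. The components are then independent and uniform among the $16$ labelled trees on their vertex sets. Four of these trees are stars, with $\alpha=3$, and twelve are paths, with $\alpha=2$. So $Z$ is conditionally a translate of $\Bin(J,1/4)$. This distribution has variance $3J/16$, and its consecutive point probabilities differ by $O(1/J)$.
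\end{proof}

\begin{proof}[Proof of Theorem \ref{T:alpha}]
By Lemma~\ref{L:super}, Theorem~\ref{T:main} applies to $\alpha$ for every sequence $p$ with $np\to c$. Interlacing two such sequences shows that the limit $\sigma^2$ depends only on $c$. It is positive by Lemma~\ref{L:smooth}.
\end{proof}

\section{Further limit theorems}\label{S:more}

The normal fluctuations persist when the number of edges is fixed. We use the monotonicity argument of Janson \cite{JansonMon}.

\begin{thm}\label{T:Gnm}
For every $c>0$ there is $\tilde\sigma(c)>0$ such that, if $2m/n\to c$, then the conclusions of Theorem~\ref{T:alpha} hold for $G(n,m)$ with $\tilde\sigma$ in place of $\sigma$.
\end{thm}

\begin{proof}
Take $p=m/\binom n2$ and let $Z=\alpha(G(n,m))$. The independence number of $G(n,j)$ is stochastically decreasing in $j$. Therefore, for all $z$ and all $\eta>0$,
\[
\Pr\bigl(\alpha(\G)\le z\bigm| -\eta\sqrt n\le e(\G)-m\le0\bigr)\le\Pr(Z\le z)\le
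\Pr\bigl(\alpha(\G)\le z\bigm|0\le e(\G)-m\le\eta\sqrt n\bigr).
\]
Apply the joint convergence in Theorem~\ref{T:main}, and then let $\eta\to0$. We find that $(Z-\E\alpha(\G))/\sqrt n$ converges to a centred normal law. Its variance $\tilde\sigma^2$ is the conditional variance of the first coordinate of the limiting vector given the second.

By Lemma~\ref{L:conc}, the fourth moment of $(Z-\E Z)/\sqrt n$ is bounded. It follows that $\E Z-\E\alpha(\G)=o(\sqrt n)$ and $\Var Z/n\to\tilde\sigma^2$. As before, $\tilde\sigma$ depends only on $c$, and it is positive by Lemma~\ref{L:smooth}.
\end{proof}

A CLT can be strengthened to a local limit theorem when the variable has a large binomial part; see, for example, Penrose and Peres \cite{PP}.

\begin{cor}
Let $Z$ be as in Lemma~\ref{L:smooth}. Then, uniformly over integers $j$,
\[
\Pr(Z=j)=\frac{1}{\sqrt{2\pi\Var Z}}\exp\left(-\frac{(j-\E Z)^2}{2\Var Z}\right)+o(n^{-1/2}).
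\]
\end{cor}

\begin{proof}
Let $k=\lceil\eta\sqrt n\,\rceil$ for a fixed $\eta>0$. By Lemma~\ref{L:smooth},
\[
\Pr(Z=j)=k^{-1}\Pr(j\le Z<j+k)+O(\eta n^{-1/2}).
\]
The same estimate holds for the normal density and its average over $[j,j+k]$. By Theorem~\ref{T:alpha} or~\ref{T:Gnm}, the two averages differ by $o(n^{-1/2})$, uniformly in $j$. Now let $\eta\to0$.
\end{proof}

Our last application shows that the independence ratio has no first order phase transition in $c$.

\begin{cor}
The function $c\mapsto\lim_n\E\alpha(G(n,c/n))/n$ is continuously differentiable on $(0,\infty)$, and $\sigma(c)$ is continuous there.
\end{cor}

\begin{proof}
Let $u_n(c)=\E\alpha(G(n,c/n))/n$. Differentiating the probability of each graph, we get
\[
u_n'(c)=\frac{\Cov(\alpha(\G),e(\G))}{nc(1-c/n)},\qquad \G\sim G(n,c/n).
\]
By Theorem~\ref{T:main} and the fourth moment bound in Lemma~\ref{L:conc}, the sequence $u_n'(c_n)$ converges whenever $c_n\to c>0$. A sequence of functions with this property converges locally uniformly to a continuous function. Since $u_n$ converges pointwise \cite{BGT}, the first claim follows. The second follows in the same way from Theorem~\ref{T:alpha}, applied to the functions $\Var\alpha(G(n,c/n))/n$.
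\end{proof}

\section{Tools from the theory of random graphs}\label{S:tools}

We begin with a standard consequence of edge exposure.

\begin{lemma}\label{L:conc}
Let $f$ be a function of $G(n,p)$ with $p=O(1/n)$, or of $G(n,m)$ with $m=O(n)$, that changes by $O(1)$ when an edge is added. Then $\E(f-\E f)^4=O(n^2)$. In particular, $\Var f=O(n)$.
\end{lemma}

\begin{proof}
In $G(n,p)$, the edge exposure martingale has bounded increments, and their conditional variances sum to $O(n^2p)$. In $G(n,m)$, revealing the $m$ edges in turn gives a martingale with $m$ bounded increments. In both cases, Freedman's inequality \cite{Freedman} gives $\Pr(|f-\E f|\ge t)\le2\exp(-\Omega(t^2/(n+t)))$. Integrating this bound proves the lemma.
\end{proof}

Next we recall the orthogonal decomposition, whose use for random graph statistics was developed by Janson \cite{JansonOrt}. For a pair $e$ of vertices, let $D_ef(G)=f(G+e)-f(G-e)$. For a set $S$ of pairs, let $D_S=\prod_{e\in S}D_e$ and $\hat f(S)=\E D_Sf(\G)$. Then
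\[
f(\G)=\sum_S\hat f(S)\prod_{e\in S}(\mathbf 1_{e\in\G}-p),
\]
the summands are orthogonal, and
\begin{equation}\label{eq:influence}
\Var f(\G)\le\sum_S|S|\,\hat f(S)^2\bigl(p(1-p)\bigr)^{|S|}=p(1-p)\sum_e\E\bigl(D_ef(\G)\bigr)^2 .
\end{equation}
We identify $S$ with the graph formed by its edges. If $S$ is a tree, then
\begin{equation}\label{eq:varY}
\Var Y_S=\bigl(c^{e(S)}/\aut(S)+o(1)\bigr)n .
\end{equation}
The following fact is also known from \cite{JansonOrt}. We include the short proof.

\begin{lemma}\label{L:trees}
The variables $Y_S/\sqrt n$, for finitely many trees $S$, converge jointly to independent centred normal variables.
\end{lemma}

\begin{proof}
Expand the $k$th cumulant of a fixed linear combination as a sum over $k$-tuples of copies of trees. A tuple contributes zero if it splits into two nonempty parts with no common edge. Otherwise its union $U$ is connected, so $v(U)\le e(U)+1$. Since $|\E(\mathbf 1_{e\in\G}-p)^j|\le p$ for all $j\ge1$, the contribution of the tuple is $O(p^{e(U)})$. Each isomorphism class of $U$ arises from $O(n^{v(U)})$ tuples. So every cumulant is $O(n)$, and those of order at least three tend to zero after scaling. Orthogonality and \eqref{eq:varY} give the covariances.
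\end{proof}

Finally, we choose $\delta$. Let $N_\tau$ be the number of components of $\HH$ isomorphic to $\tau$. Let $\HH^*$ be the marked forest obtained from $\HH$ by deleting all edges of the components that contain a cycle.

\begin{lemma}\label{L:sub}
If $\delta=\delta(c)>0$ is small enough, then the following hold.
\begin{itemize}
\item[(a)] $\Var N_\tau=O(100^{-|\tau|}n)$, uniformly in $\tau\in\calT$.
\item[(b)] The number of edges of $\HH$ outside $\HH^*$ is bounded in probability.
\item[(c)] $\|\nu\|<\infty$, and $\|\HH^*/n-\nu\|\to0$ in probability.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that $np\le2c$. The component $C(v)$ of a vertex $v$ in $\HH$ is dominated by a two-type branching process. In this process every individual has $\Bin(\lfloor\delta n\rfloor,p)$ inner children, and an inner individual also has $\Bin(n',p)$ outer children.

Let $z=10^4$. Let $A_h$ and $B_h$ be the generating functions, evaluated at $z$, of the total population up to generation $h$, starting from an inner and an outer individual respectively. Then $A_0=B_0=z$ and
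\[
A_{h+1}\le z\exp\bigl(2c(\delta A_h+B_h)\bigr),\qquad B_{h+1}\le z\exp(2c\delta A_h).
\]
Put $A^*=z\exp(2c(1+2z))$, and choose $\delta$ so that $\delta A^*\le1$ and $2c\delta A^*\le\log2$. By induction, $A_h\le A^*$ and $B_h\le2z$ for all $h$. Thus
\begin{equation}\label{eq:comp}
\Pr(|C(v)|\ge k)=O(10^{-4k})\qquad\text{uniformly in $v$ and $k$.}
\end{equation}

We have $|D_eN_\tau|\le2$. Moreover, $D_eN_\tau=0$ unless an end of $e$ lies in a component of $\HH-e$ with at least $|\tau|/2$ vertices. So (a) follows from \eqref{eq:influence} and \eqref{eq:comp}.

Given the breadth-first search tree of $C(v)$, each unexamined pair inside $C(v)$ is an edge with probability at most $p$. Hence $C(v)$ contains a cycle with probability at most $p\,\E|C(v)|^2=O(1/n)$. The expected number of vertices in such components is therefore bounded, which gives (b).

By (a), we have $N_\tau/n\to\nu_\tau$ in probability for each $\tau$. By \eqref{eq:comp}, the sum $\sum_{|\tau|\ge k}|\tau|\,\E N_\tau/n$ is $O(10^{-4k})$, and Fatou's lemma gives the same bound for $\nu$. Together with (b), this proves (c).
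\end{proof}

\section{Tree expansion for graph parameters}\label{S:main}

In this section $F$ is Lipschitz and superposable. Note that $|w_\tau|\le|\tau|$. We first show that $\E[F(\G)\mid\HH]$ is close to a linear function of the component counts. Although $\HH$ is only a small part of $\G$, symmetry then determines every coefficient $\hat F(S)$ to the required accuracy.

\subsection{Linearity of the conditional expectation}

Define
\[
L_r:=\sum_{2\le|\tau|\le r}w_\tau N_\tau,\qquad L:=\sum_{|\tau|\ge2}w_\tau N_\tau .
\]
There are at most $8^k$ marked trees on $k$ vertices. So Lemma~\ref{L:sub}(a) provides numbers $\eps_r\to0$, independent of $n$, such that
\begin{equation}\label{eq:tailsum}
\sum_{|\tau|>r}|\tau|\,(\Var N_\tau)^{1/2}\le\eps_r\sqrt n .
\end{equation}
In particular, $\Var(L-L_r)\le\eps_r^2n$.

\begin{lemma}\label{L:linear}
$\Var\bigl(\Phi_n(\HH)-L\bigr)=o(n)$.
\end{lemma}

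\begin{proof}
Take an independent copy $\tilde\HH$ of $\HH$, with corresponding variables $\tilde N_\tau$ and $\tilde L$. Put $X_\tau=\tilde N_\tau-N_\tau$. The two graphs have the same numbers of inner and of outer vertices, so
\[
\tilde\HH^*=\HH^*+\sum_{|\tau|\ge2}X_\tau e_\tau .
\]

For fixed $\tau$, typical $H$ and integers $m=O(\sqrt n)$ of either sign, we have
\[
\Phi_n(H+me_\tau)-\Phi_n(H)=mw_\tau+o(\sqrt n).
\]
This follows from \eqref{eq:super} when $|m|\ge n^{1/4}$, and from the Lipschitz property otherwise. As it holds for all such sequences, it is uniform over $|m|\le C\sqrt n$ and $\|H/n-\nu\|\le\eta_n$, for any given constant $C$ and sequence $\eta_n\to0$.

Fix $r$. Starting from $\HH^*$, add the vectors $X_\tau e_\tau$ with $2\le|\tau|\le r$ one after another. By Lemma~\ref{L:sub}(a,c), this changes $\Phi_n$ by $\sum_{2\le|\tau|\le r}w_\tau X_\tau$, up to an error that is $o(\sqrt n)$ in probability. To reach $\tilde\HH^*$, it remains to change at most $\sum_{|\tau|>r}|\tau||X_\tau|$ edges. By \eqref{eq:tailsum}, this sum has expectation at most $2\eps_r\sqrt n$. Using Lemma~\ref{L:sub}(b) and letting $r\to\infty$, we conclude that
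\[
\Delta_n:=n^{-1/2}\Bigl(\bigl(\Phi_n(\tilde\HH)-\tilde L\bigr)-\bigl(\Phi_n(\HH)-L\bigr)\Bigr)\to0
\]
in probability.

By Lemma~\ref{L:conc}, both $\Phi_n(\HH)$ and $L_r$, for fixed $r$, have fourth central moment $O(n^2)$. Since $\Var(L-L_r)\le\eps_r^2n$, the sequence $\Delta_n^2$ is uniformly integrable. Hence $\E\Delta_n^2\to0$, which is the claim.
\end{proof}

\subsection{Coefficients of the expansion}

\begin{lemma}\label{L:coefN}
Fix $\tau\in\calT$ and a nonempty set $S$ of pairs of inner vertices. Then the sequence $n^{(v(S)-e(S)-1)/2}\hat N_\tau(S)$ converges. Its limit is zero unless $S$ is a tree.
\end{lemma}

\begin{proof}
We have $|D_SN_\tau|\le2^{e(S)}$. This variable is determined by the components of the vertices of $S$ in $\HH-S$. These components converge jointly in distribution to independent finite branching trees, and they are disjoint with probability $1-o(1)$. So $\hat N_\tau(S)$ converges, which settles the case when $S$ is a tree.

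In general, let $S$ have $k$ components. Write $N_\tau$ as a sum, over vertex sets $U$ of size $|\tau|$, of the indicators that $U$ spans a component isomorphic to $\tau$. Such an indicator depends only on the pairs meeting $U$. It is therefore annihilated by $D_S$ unless every edge of $S$ meets $U$ and $U$ is connected in $\HH\cup S$.

In that case, for some $j\le|\tau|$, the components of $S$ and $j$ further vertices are joined together by $k+j-1$ edges of $\HH-S$. This has probability $O(n^jp^{k+j-1})=O(n^{1-k})$. Hence $\hat N_\tau(S)=O(n^{1-k})$. Finally, $v(S)-e(S)\le k$, with equality only for forests. So the exponent $(v(S)-e(S)-1)/2+1-k$ is negative unless $S$ is a tree.
\end{proof}

\begin{lemma}\label{L:coefF}
For every fixed nonempty $S$, the sequence $n^{(v(S)-e(S)-1)/2}\hat F(S)$ converges. Its limit is zero unless $S$ is a tree.
\end{lemma}

\begin{proof}
The coefficient $\hat F(S)$ depends only on the isomorphism class of $S$, so we may assume that all vertices of $S$ are inner. Let $Y^0_S$ be the part of the sum $Y_S$ over the copies with only inner vertices. It is a function of $\HH$, and $\Var Y_S^0=\Theta(n^{v(S)-e(S)})$. By orthogonality and the symmetry among inner vertices,
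\begin{align*}
\Cov(\Phi_n(\HH),Y^0_S)=\Cov(F(\G),Y^0_S)&=\hat F(S)\Var Y_S^0,\\
\Cov(L_r,Y^0_S)&=\hat L_r(S)\Var Y^0_S .
\end{align*}
Subtract these identities and apply the Cauchy--Schwarz inequality. Lemma~\ref{L:linear} and \eqref{eq:tailsum} give
\[
\limsup_{n\to\infty}\,n^{(v(S)-e(S)-1)/2}\,\bigl|\hat F(S)-\hat L_r(S)\bigr|\le C_S\,\eps_r ,
\]
where $C_S$ does not depend on $r$. By Lemma~\ref{L:coefN}, the claim holds with $L_r$ in place of $F$. Letting $r\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Grouping isomorphic terms in the orthogonal decomposition, we get
\[
F(\G)-\E F(\G)=\sum_S\hat F(S)Y_S ,
\]
where $S$ runs over the isomorphism classes of nonempty graphs without isolated vertices. Since $F$ is Lipschitz, the right side of \eqref{eq:influence} is at most $pn^2/2$. So the terms with $e(S)>r$ have total variance at most $pn^2/(2r)$.

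There are finitely many terms with $e(S)\le r$, and $\Var Y_S=O(n^{v(S)-e(S)})$. By Lemma~\ref{L:coefF}, those for which $S$ is not a tree have variance $o(n)$. For a tree $S$, the same lemma shows that $a_S:=\lim_n\hat F(S)$ exists. This proves \eqref{eq:expansion}.

The convergence of $\Var F(\G)/n$ now follows from orthogonality and \eqref{eq:varY}. Finally, $e(\G)-\E e(\G)=Y_{K_2}$. So the joint normal limit follows from Lemma~\ref{L:trees} and \eqref{eq:expansion}, by letting first $n\to\infty$ and then $r\to\infty$. \qed

\section{Monotone functions have thin lower tails}\label{S:tail}

In this section we prove Theorem~\ref{T:tail} by Herbst's entropy argument, letting the density vary together with the exponent. For a nonnegative random variable $Z$, let $\Ent Z=\E[Z\log Z]-\E Z\log\E Z$. Put $\psi(z)=z\log z-z+1$. The following two-point inequality is a special case of Wu's inequality for Poisson processes \cite{Wu}.

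\begin{lemma}\label{L:two}
Let $z\in[0,1]$ and $t>0$. If $Z=1$ with probability $e^{-t}$ and $Z=z$ otherwise, then $\Ent Z\le te^{-t}\psi(z)$.
\end{lemma}

\begin{proof}
Let $q=1-e^{-t}$ and $h(z)=te^{-t}\psi(z)-\Ent Z$. Direct calculation gives $h(0)=h(1)=h'(1)=0$ and
\[
h''(z)=\frac{1-q}{z}\left(t-\frac{q}{1-q+qz}\right).
\]
The expression in brackets increases with $z$ and is positive at $z=1$. So, for some $z_0\in[0,1)$, the function $h$ is concave on $[0,z_0]$ and convex on $[z_0,1]$. On the second interval $h\ge0$, because $h(1)=h'(1)=0$. On the first interval $h\ge0$, because it is nonnegative at both ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tail}]
Let $z=e^{-y}$, $Z=z^{f(I_t)}$ and $\Lambda(y,t)=\log\E Z$. Call $i\in W$ \emph{pivotal} if $f(I_t\cup\{i\})\ne f(I_t\setminus\{i\})$, and define
\[
B:=e^{-t}\sum_{i\in W}\E\left[z^{f(I_t\setminus\{i\})}\,\mathbf 1_{i\text{ is pivotal}}\right].
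\]
Differentiating the product measure gives $\partial_t\E Z=-(1-z)B$.

The entropy of a function of independent variables is at most the sum of its expected conditional entropies in the individual variables \cite[Theorem 4.10]{BLM}. Since entropy is homogeneous, Lemma~\ref{L:two} gives $\Ent Z\le t\psi(z)B$. Therefore
\begin{equation}\label{eq:HJ}
y\,\partial_y\Lambda-\Lambda=\frac{\Ent Z}{\E Z}\le-\frac{t\psi(z)}{1-z}\,\partial_t\Lambda .
\end{equation}

Now fix $s>0$ and let $t(y)=sy/(1-e^{-y})$. Then $y\,t'(y)=t(y)\psi(z)/(1-z)$. By \eqref{eq:HJ},
\[
\frac{d}{dy}\,\frac{\Lambda(y,t(y))}{y}=\frac{y\,\partial_y\Lambda-\Lambda+y\,t'(y)\,\partial_t\Lambda}{y^2}\le0 .
\]
As $y\to0$, we have $t(y)\to s$ and $\Lambda(y,t(y))/y\to-\E f(I_s)$. Hence $\Lambda(y,t(y))\le-y\,\E f(I_s)$ for all $y>0$, as required.
\end{proof}

\end{document}
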